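\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\p{\partial}
\def\Src{\mathcal S}
\def\Rec{\mathcal R}
\def\W{\mathcal W}
\def\U{\mathcal U}
\def\hS{\widehat{\mathcal S}}
\def\hR{\widehat{\mathcal R}}
\def\bra{\langle}
\def\cet{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sh}{Sh}

\title{Hyperbolic inverse problem with data on interlaced sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave equation for a magnetic Schr\"odinger operator on a complete Riemannian manifold, with sources in an open set $\Src$ and observations on an open set $\Rec$. We show that the data determine the manifold, the metric and the lower order terms, up to gauge, as soon as one minimizing geodesic meets $\Src,\Rec,\Src$ or $\Rec,\Src,\Rec$ in this order. The sets may be arbitrarily small and at a positive distance from each other. No controllability, convexity or eigenfunction bound is assumed. The result rests on a local theorem that holds for all $\Src$ and $\Rec$: the coefficients are determined in the shadow cast by $\Rec$ when it is lit from $\Src$. On the round sphere, and for bounded sets in Euclidean space, we obtain a necessary and sufficient condition. All lower order terms are determined if and only if no totally geodesic hypersurface separates $\overline\Src$ from $\overline\Rec$.
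\end{abstract}
\maketitle

\section{Introduction}

By a \emph{system} we mean a quadruple $(M,g,A,q)$. Here $(M,g)$ is a connected and complete Riemannian manifold without boundary, of dimension $n \ge 2$, $A$ is a real one-form, and $q$ is a real function that is bounded from below. All objects are smooth, and $M$ need not be compact. We write
$$
P = (d+iA)^*(d+iA) + q,
$$
a self-adjoint first order perturbation of $-\Delta_g$, and let $u^f$ be the solution of
\begin{equation}\label{eq_wave}
\begin{cases}
(\p_t^2 + P)u = f, & \text{in $\R \times M$},\\
u = 0, & \text{for $t \le 0$}.
\end{cases}
\end{equation}
Two nonempty open sets $\Src,\Rec \subset M$ and a time $T \in (0,\infty]$ give rise to the response operator
$$
\Lambda^T_{\Src,\Rec} f = u^f|_{(0,T)\times\Rec},
\quad f \in C_0^\infty((0,T)\times\Src).
$$
The inverse problem is to find the system from $\Lambda^T_{\Src,\Rec}$.

If $\Src$ and $\Rec$ intersect and $T=\infty$, the problem is uniquely solvable on every manifold \cite{HLOS,SS}. For sets at a positive distance, the known results impose global hypotheses on the unknown medium. In the analogous problem with $\Src$ and $\Rec$ on the boundary, Lassas and Oksanen \cite{LO14} recovered the metric under exact controllability or the Hassell--Tao condition. Kian, Kurylev, Lassas and Oksanen \cite{KKLO} recovered the lower order terms near a strictly convex $\Rec$, and along a convex foliation, again under exact controllability. On closed manifolds, Ylinen \cite{Yl} recovered the metric when the normalized eigenfunctions satisfy $\|\phi_\lambda\|_{L^2(\Rec)} \ge ce^{-C\lambda^\theta}$ for some $\theta<1/2$. He also constructed non-isometric manifolds with equal data, so some hypothesis is necessary.

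We show that a condition on the position of three points is enough, whatever the medium is.

Let us describe the gauge invariance. Let $(M_j,g_j,A_j,q_j)$, $j=1,2$, be two systems of the same dimension. An \emph{equivalence} on an open set $U \subset M_1$ is a pair $E=(F,\kappa)$, where $F:U\to M_2$ is a diffeomorphism onto an open set, $\kappa \in C^\infty(U)$ satisfies $|\kappa|=1$, and
\begin{equation}\label{gauge}
F^*g_2=g_1, \quad F^*A_2 = A_1 - i\kappa^{-1}d\kappa, \quad F^*q_2=q_1
\quad \text{on $U$}.
\end{equation}
In terms of the operator $E^*u=\kappa\,(u\circ F)$, this says that $P_1E^*=E^*P_2$.

Only the smooth structures of the measurement sets are taken to be known. Thus we fix nonempty open sets $\Src,\Rec \subset M_1$ and diffeomorphisms $\Phi$ and $\Psi$ from $\Src$ and $\Rec$ onto open subsets of $M_2$. The two systems have the same data if
\begin{equation}\label{data}
\Lambda^T_{1,\Src,\Rec}\,\Phi^* = \Psi^*\,\Lambda^T_{2,\Phi(\Src),\Psi(\Rec)}.
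\end{equation}

We write $d$ for the Riemannian distance, and say that $y$ lies \emph{between} $x$ and $z$ if
\begin{equation}\label{between}
d(x,y)+d(y,z)=d(x,z).
\end{equation}
The \emph{shadow} of a set $V$ lit from a set $U$ is
$$
\Sh(U,V)=\{z;\ \text{(\ref{between}) holds for some $x\in U$ and $y \in V$}\}.
$$
Let $(\hS,\hR)$ be the smallest pair of subsets of $M_1$ such that
$$
\Src\subset\hS,\quad \Rec\subset\hR,\quad
\Sh(\hS,\hR)\subset\hR,\quad \Sh(\hR,\hS)\subset\hS.
$$
It is obtained from $(\Src,\Rec)$ by taking shadows repeatedly. Our local result makes no assumption on the sets.

\begin{theorem}\label{th_local}
Suppose that (\ref{data}) holds with $T=\infty$. Then $(\Phi,1)$ and $(\Psi,1)$ extend to equivalences on open neighborhoods of $\hS$ and $\hR$, respectively.
\end{theorem}

Suppose, for instance, that the Riemannian manifold is known and that $\Phi$ and $\Psi$ are the inclusions. Each point of $\hR$ is joined to $\Rec$ by a path in $\hR$, and likewise for $\hS$, so the extended isometries are the identity. Theorem \ref{th_local} then says that $q$, and $A$ up to gauge, are determined near each of $\hS$ and $\hR$.

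We call $\Src$ and $\Rec$ \emph{interlaced} if a point in the closure of one of them lies between two points in the closure of the other. The following global theorem is our main result.

\begin{theorem}\label{th_global}
Suppose that (\ref{data}) holds with $T=\infty$. Suppose also that $\Src$ and $\Rec$ are interlaced in $M_1$ or, more generally, that the closures of $\hS$ and $\hR$ intersect. Then there is an equivalence $(F,\kappa)$ on all of $M_1$ such that $F$ is an isometry onto $M_2$ and
$$
F|_\Src=\Phi,\quad F|_\Rec=\Psi,\quad \kappa|_{\Src\cup\Rec}=1.
$$
\end{theorem}

No condition is imposed on the second system. In Section \ref{sec_compl} we show that any $T>3\diam(M_1)$ suffices when $M_1$ is compact and the three points belong to the open sets themselves.

\begin{example}\label{ex_three}
In any system, take three distinct points on a minimizing geodesic. Let $\Src$ be a neighborhood of the middle point and $\Rec$ a neighborhood of the two outer points, however small. Then $\Lambda^\infty_{\Src,\Rec}$ determines the system.
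\end{example}

This is new already on the round sphere. If the neighborhoods are small, some great circle avoids their closures, and the spherical harmonics concentrating on it violate both exact controllability and the bound of \cite{Yl}.

\begin{example}
If $\Src$ meets two components of $M\setminus\overline\Rec$, then the sets are interlaced for every complete metric on $M$.
\end{example}

\begin{example}\label{ex_compact}
Let $(M,g)$ be a known simply connected manifold without conjugate points, for example Euclidean or hyperbolic space, and let $A$ and $q$ be known outside a compact set. Then $\Lambda^\infty_{\Src,\Rec}$ determines $A$ and $q$, up to gauge, for all nonempty open $\Src$ and $\Rec$.
\end{example}

In two model geometries the hypothesis of Theorem \ref{th_global} is also necessary. We say that a great sphere in $\Sph^n$, or a hyperplane in $\R^n$, is \emph{separating} if $\overline\Src$ and $\overline\Rec$ lie in different components of its complement.

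\begin{theorem}\label{th_sharp}
Let $(M_1,g_1)$ be the round sphere $\Sph^n$ or the Euclidean space $\R^n$, and let $\Src$ and $\Rec$ be nonempty, open and bounded.
\begin{itemize}
\item[(i)] If there is no separating hypersurface, then the closures of $\hS$ and $\hR$ intersect. Hence Theorem \ref{th_global} applies to all $A_1$ and $q_1$.
\item[(ii)] If $H$ is a separating hypersurface, then there are bounded potentials $q_1,q_2$ on $M_1$ that give the same $\Lambda^\infty_{\Src,\Rec}$, with $A_1=A_2=0$, and satisfy $dq_1\ne dq_2$ at every point of $H$.
\item[(iii)] If $M_1=\Sph^n$ and a separating hypersurface exists, then every point outside the closure of $\hS\cup\hR$ lies on one.
\end{itemize}
\end{theorem}

Thus on the sphere Theorem \ref{th_local} gives the exact region of determination. Taking for $\Src$ and $\Rec$ two almost complementary hemispheres, we also see that (\ref{between}) cannot be replaced in Theorem \ref{th_global} by an equality up to a fixed small error.

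We use the Boundary Control method \cite{Be,BK,KKL} and Tataru's unique continuation theorem \cite{Ta}. The difficulty with disjoint data is that they do not give the norms of waves, and the hypotheses of the earlier works serve to bound these norms. We instead look only at a short time window after the first arrival of a wave along a geodesic through $\Rec$. In this window the unknown medium between the two sets can be eliminated without being reconstructed. What remains is a short time problem with coinciding sources and receivers.

The heuristic that a receiver can act as a source for the medium behind it is known in seismology as the virtual source method \cite{BC}. In dimension one it amounts to the familiar fact that a wave coming from the left gives the Weyl function of the right half-line. Proposition \ref{prop_arrival} is an exact version of this idea in all dimensions, for an arbitrarily small aperture.

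Let us list further related work. Lassas and Oksanen \cite{LO10} solved the boundary problem when the closures of $\Src$ and $\Rec$ intersect, and when data are given between each pair of three sets. Section \ref{sec_contact} is an interior counterpart of the first of these results. On closed manifolds, the metric was recovered in \cite{LNOY} under a uniform lower bound for eigenfunctions. Self-adjoint lower order terms were recovered in \cite{LLSSZ} under geometric control and a symmetry condition on distance functions. Ylinen \cite{Yl} also proved uniqueness when the metric is known on a connected set meeting both $\Src$ and $\Rec$. Alternating boundary arcs appear in the two-dimensional fixed frequency result \cite{IUY}, and one-dimensional transmission data were studied in \cite{Ra}. The examples in Theorem \ref{th_sharp}(ii) use separation of variables, as do those of \cite{DKN,Yl}.

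Our theorems concern interior sets and self-adjoint operators. They do not contain the results of \cite{KKLO}, where the data are on the boundary and the coefficients may be complex.

\subsection{Outline of the paper}

Section \ref{sec_tools} recalls unique continuation and Blagove\v{s}\v{c}enski\u{\i}'s identity, and shows that there is a largest pair of sets $\Src^*\supset\Src$, $\Rec^*\supset\Rec$ on which the two systems have the same data. In Section \ref{sec_local} we prove that a minimizing geodesic starting in $\Src^*$ cannot leave $\Rec^*$, which gives Theorem \ref{th_local}. In Section \ref{sec_global} we show that $\Src^*=\Rec^*=M_1$ once the closures of these sets meet, and deduce Theorem \ref{th_global}. Section \ref{sec_compl} treats finite measurement times and proves Theorem \ref{th_sharp}.

\section{Tools for the inverse problem}\label{sec_tools}

\subsection{Approximate controllability}

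The operator $P$ is bounded from below and essentially self-adjoint on $C_0^\infty(M)$, see \cite{Sh}. We write $\bra\cdot,\cdot\cet$ for the inner product of $L^2(M)$, linear in the first argument, and set
$$
W(t)=\frac{\sin(t\sqrt P)}{\sqrt P}.
$$
This operator is bounded, self-adjoint and odd in $t$. For $b\in C_0^\infty(M)$, the function $W(t)b$ is the smooth solution of the homogeneous wave equation with initial data $(0,b)$. By finite speed of propagation and completeness, $W(t)$ preserves $C_0^\infty(M)$, and so it acts on distributions by duality.

A \emph{source in} an open set $U$ is a smooth function $f$ supported in $[0,\infty)\times K$ for some compact $K\subset U$. For such $f$,
\begin{equation}\label{duhamel}
u^f(t)=\int_0^t W(t-s)f(s)\,ds.
\end{equation}
If $(t,x)\in\supp u^f$, then $d(x,x')\le t-t'$ for some $(t',x')\in\supp f$. In particular, if $f$ vanishes in a cone $\{(t,x);\ t+d(z,x)<c\}$, then so does $u^f$.

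For an open set $\Omega\subset M$, let $d_\Omega$ be the distance defined by paths in $\Omega$. We use Tataru's theorem \cite{Ta} in the following standard form, see also \cite{KKL}. It is obtained by applying the theorem in a chain of small balls along a path in $\Omega$.

\begin{lemma}\label{lem_uc}
Let $z\in\Omega$ and $-\infty\le t_-<t_+\le\infty$. Let $u$ be a smooth solution of $(\p_t^2+P)u=0$ in $(t_-,t_+)\times\Omega$ that vanishes near $(t_-,t_+)\times\{z\}$. Then $u(t,x)=0$ whenever $d_\Omega(z,x)<\infty$ and
$$
t_-+d_\Omega(z,x)<t<t_+-d_\Omega(z,x).
$$
\end{lemma}

For open $U\subset M$ and $\rho\in(0,\infty]$ we define
\begin{align*}
M(U,\rho)&=\{x\in M;\ d(x,U)<\rho\},\\
\W(U,\rho)&=\operatorname{span}\{W(t)b;\ |t|<\rho,\ b\in C_0^\infty(U)\}.
\end{align*}
Then $\W(U,\rho)\subset C_0^\infty(M(U,\rho))$. Open balls are denoted by $B(x,\rho)$.

\begin{lemma}\label{lem_control}
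A distribution that annihilates $\W(U,\rho)$ vanishes in $M(U,\rho)$. In particular, $\W(U,\rho)$ is dense in $L^2(M(U,\rho))$, and $x\in M(U,\rho)$ if and only if $u(x)\ne0$ for some $u\in\W(U,\rho)$.
\end{lemma}
\begin{proof}
Suppose that $\bra u,\mu\cet=0$ for all $u\in\W(U,\rho)$. Then $w(t)=W(t)\mu$ vanishes in $(-\rho,\rho)\times U$. Let $w_\eta$ be the convolution of $w$ in time with a mollifier supported in $(-\eta,\eta)$. As $P^kw_\eta=(-\p_t^2)^kw_\eta$ for all $k$, elliptic regularity shows that $w_\eta$ is smooth. By Lemma \ref{lem_uc}, $\p_tw_\eta(0)=0$ in $M(U,\rho-\eta)$. The claim follows since $\p_tw_\eta(0)\to\mu$ as $\eta\to0$.
\end{proof}

\subsection{Compatible equivalences}

Let $E=(F,\kappa)$ be an equivalence on $U$. For $b\in C_0^\infty(U)$ we set $E_*b=(\overline\kappa b)\circ F^{-1}$, extended by zero. The operator $E_*$ is the adjoint of $E^*$, and $E_*P_1=P_2E_*$.

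We say that equivalences $E_U$ and $E_V$, on nonempty open sets $U$ and $V$, are \emph{$T$-compatible} if
\begin{equation}\label{compat}
W_1(t)b=E_V^*\,W_2(t)E_{U*}b \quad\text{on $V$},
\qquad b\in C_0^\infty(U),\ |t|<T.
\end{equation}
When $T=\infty$ we call them \emph{compatible}. Condition (\ref{compat}) can be written as
\begin{equation}\label{compat_weak}
\bra W_1(t)b,b'\cet=\bra W_2(t)E_{U*}b,E_{V*}b'\cet,
\quad b\in C_0^\infty(U),\ b'\in C_0^\infty(V),
\end{equation}
so it is symmetric in $E_U$ and $E_V$. By (\ref{duhamel}), it is also equivalent to
\begin{equation}\label{compat_source}
u_1^f=E_V^*\,u_2^{E_{U*}f}\quad\text{on $(-\infty,T)\times V$, for all sources $f$ in $U$}.
\end{equation}

For the Laplacian on a closed manifold, the next lemma appears in \cite{Yl}.

\begin{lemma}\label{lem_start}
Suppose that (\ref{data}) holds, and that $T=\infty$ or $T>\diam(M_1)$. Then $(\Phi,1)$ and $(\Psi,1)$ are $T$-compatible equivalences.
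\end{lemma}
\begin{proof}
By (\ref{duhamel}) and (\ref{data}),
\begin{equation}\label{start}
W_1(t)\Phi^*b=\Psi^*W_2(t)b\quad\text{on $\Rec$},
\qquad b\in C_0^\infty(\Phi(\Src)),\ |t|<T.
\end{equation}
We differentiate twice in $t$ and use $\p_t^2W_j=-P_jW_j=-W_jP_j$. The first form shows that the differential operator $P_1-\Psi^*P_2(\Psi^*)^{-1}$ on $\Rec$ annihilates $\W_1(\Src,T)$. This space is dense in $L^2(M_1)$, so the operator is zero. The second form, together with (\ref{start}) for $P_2b$, gives
$$
W_1(t)(P_1\Phi^*b-\Phi^*P_2b)=0\quad\text{on $\Rec$}.
$$
Thus $P_1\Phi^*b-\Phi^*P_2b$ is orthogonal to $\W_1(\Rec,T)$, and it vanishes. Hence both pairs are equivalences, and (\ref{start}) is their compatibility.
\end{proof}

\begin{lemma}\label{lem_compat}
Let $E_U=(F_U,\kappa_U)$ be an equivalence on a nonempty open set $U$.
\begin{itemize}
\item[(a)] If an equivalence $(F,\kappa)$ on $V$ is $T$-compatible with $E_U$, then $d_2(F_U(x),F(y))=d_1(x,y)$ for all $x\in U$ and $y\in V$ with $d_1(x,y)<T$.
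\item[(b)] The equivalences that are $T$-compatible with $E_U$, and are defined on subsets of $M_1(U,T)$, are all restrictions of a largest one.
\item[(c)] An equivalence on a connected open set is compatible with $E_U$ if its restriction to some nonempty open subset is.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $U'\subset U$ be an open neighborhood of $x$ and let $\rho\le T$. By Lemma \ref{lem_control} and (\ref{compat}), $y\in M_1(U',\rho)$ if and only if $F(y)\in M_2(F_U(U'),\rho)$. Now let $U'$ shrink to $x$.

(b) Let $(F,\kappa)$ and $(F',\kappa')$ be two such equivalences. If $y$ is in both domains, then the functional
$$
u\mapsto\kappa(y)u(F(y))-\kappa'(y)u(F'(y))
$$
annihilates $\W_2(F_U(U),T)$. By (a), both $F(y)$ and $F'(y)$ lie in $M_2(F_U(U),T)$. Lemma \ref{lem_control} gives $F(y)=F'(y)$ and $\kappa(y)=\kappa'(y)$. Similarly, if $F(y)=F'(y')$, then $u\mapsto u(y)/\kappa(y)-u(y')/\kappa'(y')$ annihilates $\W_1(U,T)$, whence $y=y'$. So the union of all these equivalences is well defined and injective, and it satisfies (\ref{gauge}) and (\ref{compat}).

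(c) The difference of the two sides of (\ref{compat}) solves the homogeneous wave equation on $\R\times V$, so Lemma \ref{lem_uc} applies.
\end{proof}

Suppose that (\ref{data}) holds with $T=\infty$. Let $E_\Rec$ be the largest equivalence compatible with $(\Phi,1)$, and let $E_\Src$ be the largest equivalence compatible with $E_\Rec$. We denote their domains by $\Rec^*$ and $\Src^*$. They extend $(\Psi,1)$ and $(\Phi,1)$, and we write
$$
E_\Src=(\Phi,\kappa_\Src),\qquad E_\Rec=(\Psi,\kappa_\Rec).
$$
An equivalence compatible with $E_\Src$ is compatible with $(\Phi,1)$. Therefore \emph{each of $E_\Src$ and $E_\Rec$ is the largest equivalence compatible with the other}.

\subsection{Blagove\v{s}\v{c}enski\u{\i}'s identity}

In our notation the identity of \cite{Bl} is the product formula for sines,
\begin{equation}\label{blago}
W(s)W(t)=\frac12\int_{t-s}^{t+s}W(\sigma)\,d\sigma.
\end{equation}

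\begin{lemma}\label{lem_unitary}
Let $E=(F,\kappa)$ be an equivalence on $\omega$ that is $2\rho$-compatible with itself. Then there is a unitary operator
$$
\U:L^2(M_1(\omega,\rho))\to L^2(M_2(F(\omega),\rho))
$$
such that $\U W_1(t)b=W_2(t)E_*b$ for $|t|<\rho$ and $b\in C_0^\infty(\omega)$. If $\omega'\subset\omega$ is open and $0<\rho'\le\rho$, then $\U$ maps $L^2(M_1(\omega',\rho'))$ onto $L^2(M_2(F(\omega'),\rho'))$. For $u\in\W_1(\omega,\rho)$ we have $\U P_1u=P_2\U u$, and $u=E^*\U u$ on $\omega$.
\end{lemma}
\begin{proof}
By (\ref{blago}) and (\ref{compat_weak}), the map $W_1(t)b\mapsto W_2(t)E_*b$ preserves inner products. Its linear extension takes $\W_1(\omega',\rho')$ onto $\W_2(F(\omega'),\rho')$, and the first two claims follow from Lemma \ref{lem_control}. The last two follow from $P_jW_j=W_jP_j$ and from (\ref{compat}).
\end{proof}

\section{Local determination in the shadow}\label{sec_local}

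\subsection{A first arrival argument}

Consider a minimizing geodesic that starts in $U$ and leaves $V$ at a point $p$. The next proposition gives data with coinciding sources and receivers at points of $V$ arbitrarily close to $p$. The length of the time interval does not shrink as these points approach $p$.

\begin{proposition}\label{prop_arrival}
Let $E_U=(F_U,\kappa_U)$ and $E_V=(F,\kappa)$ be $T$-compatible equivalences on $U$ and $V$. Let $\gamma:[-a,\ell]\to M_1$ be a minimizing unit speed geodesic such that $a>0$, $a+\ell<T$, and
$$
\gamma([-a,0])\subset U,\qquad \gamma([t_0,\ell))\subset V
\quad\text{for some $t_0\in(0,\ell)$}.
$$
Then $F(\gamma(t))$ converges as $t\to\ell$. For every small enough $\epsilon>0$ there is an open set $\omega$ such that $\gamma((\ell-\epsilon,\ell))\subset\omega\subset V$ and $E_V|_\omega$ is $2\epsilon$-compatible with itself.
\end{proposition}
\begin{proof}
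\emph{Step 1. The geodesic in $M_2$.}
Write $\gamma_1=\gamma$, and let $\gamma_2:[-a,\ell]\to M_2$ be the geodesic that equals $F_U\circ\gamma_1$ on $[-a,0]$. Let $t\in[0,\ell]$ satisfy $\gamma_1(t)\in V$. By Lemma \ref{lem_compat}(a), the point $F(\gamma_1(t))$ is at distance $t$ from $\gamma_2(0)$ and at distance $a+t$ from $\gamma_2(-a)$. A minimizing path has no corners, so
\begin{equation}\label{same_geodesic}
F(\gamma_1(t))=\gamma_2(t)\quad\text{if $t\in[0,\ell]$ and $\gamma_1(t)\in V$}.
\end{equation}
Letting $t\to\ell$, we get the first claim and see that $\gamma_2$ is minimizing on $[-a,\ell]$. We set
$$
s_j=\gamma_j(0),\qquad p_j=\gamma_j(\ell),\qquad r=\gamma_1(t_0).
$$
Since $a>0$, the segment $\gamma_j([0,\ell])$ is the only minimizing geodesic from $s_j$ to $p_j$. Hence the delay
$$
D_j(x)=d_j(s_j,x)+d_j(x,p_j)-\ell
$$
is nonnegative on $M_j$ and vanishes only on this segment.

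\emph{Step 2. Cutoff functions.}
Fix $t_1\in(t_0,\ell)$. Choose $\chi_j\in C_0^\infty(M_j)$ so that $\chi_j=1$ near $\gamma_j([0,t_0])$ and $\chi_j=0$ near $\gamma_j([t_1,\ell])$. Choose $\zeta_1\in C_0^\infty(V\cap B(s_1,\ell))$ so that $\zeta_1=1$ near $\gamma_1([t_0,t_1])$, and let $\zeta_2=\zeta_1\circ F^{-1}$, extended by zero. By (\ref{same_geodesic}), $\zeta_2=1$ near $\gamma_2([t_0,t_1])$. The compact set
$$
K_j=\supp(d\chi_j)\cap\supp(1-\zeta_j)
$$
does not meet $\gamma_j([0,\ell])$, so $D_j>0$ on $K_j$.

We need one more compact set and one more delay function,
\begin{align*}
K&=F^{-1}\big(\supp(d\zeta_2)\cap\supp\chi_2\big)\subset M_1,\\
D(x)&=d_1(r,x)+d_2(F(x),p_2)-(\ell-t_0),\quad x\in K.
\end{align*}
For $x\in K$, Lemma \ref{lem_compat}(a) gives $d_1(s_1,x)=d_2(s_2,F(x))$. Therefore
$$
D(x)=D_2(F(x))+\big(t_0+d_1(r,x)-d_1(s_1,x)\big),
$$
and both terms are nonnegative. If the first term vanishes, then $F(x)=\gamma_2(t)$ for some $t\in[0,\ell]$, and $t<t_0$ by the definition of $K$. Then $d_1(s_1,x)=t<t_0$ and the second term is positive. Thus $D>0$ on $K$.

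Let $\epsilon>0$ be so small that $2\epsilon<a$, $\epsilon<\ell-t_0$, $\chi_j=0$ on $B(p_j,\epsilon)$, and
\begin{equation}\label{delays}
D_j\ge3\epsilon\ \text{ on $K_j$},\qquad D\ge3\epsilon\ \text{ on $K$}.
\end{equation}
We define
$$
\omega=\{x\in V;\ d_1(x,p_1)<\epsilon,\ d_2(F(x),p_2)<\epsilon,\ d_V(r,x)<\ell-t_0\}.
$$
This set is open and contains $\gamma((\ell-\epsilon,\ell))$.

\emph{Step 3. Replacing the source.}
Let $h$ be a source in $\omega$, and write $v_1=u_1^h$ and $v_2=u_2^{E_{V*}h}$. In view of (\ref{compat_source}), we have to show that
\begin{equation}\label{goal}
v_1=E_V^*v_2\quad\text{on $(-\infty,2\epsilon)\times\omega$}.
\end{equation}
By finite speed of propagation,
\begin{equation}\label{supp_v}
t\ge d_j(x,p_j)-\epsilon\quad\text{for $(t,x)\in\supp v_j$}.
\end{equation}
Set $f_j=\zeta_j[P_j,\chi_j]v_j$. As $\chi_j$ vanishes on the support of the source of $v_j$,
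$$
(\p_t^2+P_j)(\chi_jv_j-u_j^{f_j})=(1-\zeta_j)[P_j,\chi_j]v_j.
$$
On the support of the right-hand side we have $x\in K_j$, so $t+d_j(s_j,x)\ge\ell+2\epsilon$ by (\ref{delays}) and (\ref{supp_v}). Finite speed of propagation gives
\begin{equation}\label{replace1}
\chi_jv_j=u_j^{f_j}\quad\text{when $t+d_j(s_j,x)<\ell+2\epsilon$}.
\end{equation}

Next we move $f_2$ to $M_1$. Let $\tilde f=E_V^*f_2$ and $\tilde v=E_V^*(\zeta_2\chi_2v_2)$, both extended by zero. Then $\tilde f$ is a source in $V$, $E_{V*}\tilde f=f_2$, and
$$
(\p_t^2+P_1)(\tilde v-u_1^{\tilde f})=E_V^*\big([P_2,\zeta_2]\chi_2v_2\big).
$$
On the support of the right-hand side we have $x\in K$ and $t\ge d_2(F(x),p_2)-\epsilon$. By (\ref{delays}), $t+d_1(r,x)\ge\ell-t_0+2\epsilon$ there. Hence
\begin{equation}\label{replace2}
\tilde v=u_1^{\tilde f}\quad\text{when $t+d_1(r,x)<\ell-t_0+2\epsilon$}.
\end{equation}

\emph{Step 4. Unique continuation.}
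Near the half-line $(-\infty,\ell+2\epsilon)\times\{s_1\}$ we have
$$
u_1^{f_1}=v_1=E_U^*v_2=E_U^*u_2^{f_2}=u_1^{\tilde f}.
$$
The first and third equalities come from (\ref{replace1}). The second and fourth are (\ref{compat_source}), with $U$ and $V$ interchanged, for the sources $h$ and $\tilde f$. Here we use $\ell+2\epsilon<T$.

Both $u_1^{f_1}$ and $u_1^{\tilde f}$ are waves on $M_1$. They solve the homogeneous equation on $\R\times\Omega$, where $\Omega$ is the complement of the compact set
$$
\supp(d\chi_1)\cup F^{-1}\big(\supp\zeta_2\cap\supp(d\chi_2)\big).
$$
By (\ref{same_geodesic}) and the choice of $\chi_j$, the set $\Omega$ contains $\gamma_1([0,t_0])$. So $d_\Omega(s_1,r)=t_0$, and Lemma \ref{lem_uc} shows that $u_1^{f_1}=u_1^{\tilde f}$ near the half-line
$$
(-\infty,\ell-t_0+2\epsilon)\times\{r\}.
$$
Near this half-line, (\ref{replace1}) gives $u_1^{f_1}=v_1$ and (\ref{replace2}) gives $u_1^{\tilde f}=E_V^*v_2$. Thus $v_1-E_V^*v_2$ vanishes near it. This difference solves the homogeneous equation on $\R\times V$, because the two sources cancel. By Lemma \ref{lem_uc}, it vanishes whenever $t+d_V(r,x)<\ell-t_0+2\epsilon$. This implies (\ref{goal}).
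\end{proof}

\subsection{Recovery from short time data}

The following is a local form of the Boundary Control method. The localization by differences of balls is standard, see for example \cite{KKL,HLOS}, and the way in which the gauge function is obtained follows \cite{KKLO}.

\begin{proposition}\label{prop_bc}
Let $E=(F,\kappa)$ be an equivalence on $\omega$ that is $2\epsilon$-compatible with itself. Let $y_1\in\omega$ and $y_2=F(y_1)$. Suppose that the injectivity radius of $M_j$ exceeds $\epsilon$ throughout $B(y_j,\epsilon)$, $j=1,2$. Then there is an equivalence on $B(y_1,\epsilon/2)$ that coincides with $E$ near $y_1$.
\end{proposition}
\begin{proof}
Write $B_j=B(y_j,\epsilon/2)$. The map
$$
G=\exp_{y_2}\circ\, dF(y_1)\circ\exp_{y_1}^{-1}:B_1\to B_2
$$
is a diffeomorphism, and $G=F$ near $y_1$. Let $\U$ be given by Lemma \ref{lem_unitary} with $\rho=\epsilon$, and abbreviate $\W_1=\W_1(\omega,\epsilon)$. If $z\in\omega$ and $0<\rho\le\epsilon$, then $B(z,\rho)=M_1(B(z,\delta),\rho-\delta)$ for small $\delta$, and similarly in $M_2$. Hence $\U$ maps $L^2(B(z,\rho))$ onto $L^2(B(F(z),\rho))$. Being unitary, it intertwines the multiplications by the indicator functions of these two balls.

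Let $x_1=\exp_{y_1}(\rho\xi)$, where $|\xi|=1$ and $0<\rho<\epsilon/2$, and let $x_2=G(x_1)$. Fix a small $\delta\in(0,\epsilon/2)$, and set $z_1=\exp_{y_1}(-\delta\xi)$ and $z_2=F(z_1)=G(z_1)$. For small $\eta>0$ define
$$
Z_{j,\eta}=B(y_j,\rho+\eta)\setminus B(z_j,\rho+\delta-\eta).
$$
The geodesic from $z_j$ through $y_j$ to $x_j$ is minimizing, so $Z_{j,\eta}$ is a neighborhood of $x_j$. A point $x$ in the closure of every $Z_{j,\eta}$ satisfies $d_j(y_j,x)\le\rho$ and $d_j(z_j,x)\ge\rho+\delta$, and this forces $x=x_j$. Thus $Z_{j,\eta}$ shrinks to $x_j$ as $\eta\to0$. By the intertwining property,
\begin{equation}\label{caps}
\bra u,u'\cet_{L^2(Z_{1,\eta})}=\bra\U u,\U u'\cet_{L^2(Z_{2,\eta})},
\quad u,u'\in\W_1.
\end{equation}

By Lemma \ref{lem_control}, the functionals $u\mapsto u(x_1)$ and $u\mapsto(\U u)(x_2)$ are nonzero on $\W_1$. Choose $u_0\in\W_1$ on which neither vanishes. We divide (\ref{caps}) for the pair $(u,u_0)$ by (\ref{caps}) for the pair $(u_0,u_0)$, and let $\eta\to0$. The result is
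$$
\frac{u(x_1)}{u_0(x_1)}=\frac{(\U u)(x_2)}{(\U u_0)(x_2)}.
$$
So there is a unique nowhere vanishing function $k$ on $B_1\setminus\{y_1\}$ such that
\begin{equation}\label{pointwise}
u=k\,G^*\U u,\quad u\in\W_1.
\end{equation}
It is smooth, since $k=u_0/G^*\U u_0$ near $x_1$. As $u=E^*\U u$ on $\omega$, we have $k=\kappa$ near $y_1$, and $k$ extends smoothly to $B_1$.

Applying (\ref{pointwise}) to $u$ and to $P_1u$ gives $P_1(kG^*\U u)=kG^*P_2\U u$. The restrictions of the functions $\U u$ are dense in $L^2(B_2)$, so $P_1kG^*=kG^*P_2$. The second order terms of this identity show that $G$ is an isometry. The first order terms give $dk/k=i(G^*A_2-A_1)$. Hence $|k|$ is constant, and the constant is $|\kappa|=1$. Thus $(G,k)$ is the required equivalence.
\end{proof}

\subsection{Recovery in the shadow}

In the rest of this section and in Section \ref{sec_global}, we assume (\ref{data}) with $T=\infty$.

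\begin{proposition}\label{prop_closed}
We have $\Sh(\Src^*,\Rec^*)\subset\Rec^*$ and $\Sh(\Rec^*,\Src^*)\subset\Src^*$.
\end{proposition}
\begin{proof}
By symmetry it suffices to prove the first inclusion. Let $y\in\Rec^*$ lie between $x\in\Src^*$ and $z$, and suppose that $z\notin\Rec^*$. There is a minimizing unit speed geodesic $\gamma$ from $x$ through $y$ to $z$. Let $p$ be its first point after $y$ that is not in $\Rec^*$. As $\Src^*$ is open and $p\ne y$, we can parametrize $\gamma$ so that $\gamma(-a)=x$, $\gamma(\ell)=p$, and the hypotheses of Proposition \ref{prop_arrival} hold for $E_U=E_\Src$ and $E_V=E_\Rec$. This is possible also when $x=y$.

Let $\epsilon>0$ be small and set $y_1=\gamma(\ell-\epsilon/4)$. Both $y_1$ and $\Psi(y_1)$ converge as $\epsilon\to0$, so the condition on the injectivity radii in Proposition \ref{prop_bc} holds for small $\epsilon$. Propositions \ref{prop_arrival} and \ref{prop_bc} give an equivalence on $B(y_1,\epsilon/2)$ that coincides with $E_\Rec$ near $y_1$. It is compatible with $E_\Src$ by Lemma \ref{lem_compat}(c). Hence $p\in B(y_1,\epsilon/2)\subset\Rec^*$, a contradiction.
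\end{proof}

\begin{proof}[Proof of Theorem \ref{th_local}]
Proposition \ref{prop_closed} and the minimality of $(\hS,\hR)$ give $\hS\subset\Src^*$ and $\hR\subset\Rec^*$. The required extensions are $E_\Src$ and $E_\Rec$.
\end{proof}

\section{Reconstruction of the whole system}\label{sec_global}

\subsection{Overlapping sets}

\begin{lemma}\label{lem_overlap}
If $\Src^*\cap\Rec^*\ne\emptyset$, then the conclusion of Theorem \ref{th_global} holds.
\end{lemma}
\begin{proof}
A common point $x$ lies between $x$ and any $z\in M_1$. By Proposition \ref{prop_closed}, $\Src^*=\Rec^*=M_1$. Differentiating (\ref{compat}) at $t=0$ gives $b=E_\Rec^*E_{\Src*}b$ for all $b\in C_0^\infty(M_1)$, so $E_\Src=E_\Rec$. Finally, a local isometry from a complete manifold to a connected one is surjective.
\end{proof}

\subsection{Gluing at a point of contact}\label{sec_contact}

Consider first a single system. By elliptic regularity, $e^{-P}$ maps $L^2(M)$ continuously to $C^\infty(M)$. Hence there is a smooth map $e:M\to L^2(M)$ such that
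$$
(e^{-P}u)(x)=\bra u,e(x)\cet,\qquad
e^{-P}b=\int_Mb(x)e(x)\,dV_g(x),
$$
for $u\in L^2(M)$ and $b\in C_0^\infty(M)$. Derivatives of $e$ are taken in local coordinates.

\begin{lemma}\label{lem_cyclic}
For any $p\in M$, the vectors $e^{-tP}\p^\alpha e(p)$, where $t\ge0$ and $\alpha$ runs over all multi-indices, span a dense subspace of $L^2(M)$.
\end{lemma}
\begin{proof}
Let $u$ be orthogonal to these vectors, and let $\Pi$ be the spectral measure of $P$. The finite measures $\nu_\alpha=\bra\Pi(\cdot)u,\p^\alpha e(p)\cet$ are supported on a half-line and have zero Laplace transform, so they vanish. For a bounded interval $I$, the function
$$
w(\tau,x)=\bra\cosh(\tau\sqrt P)\Pi(I)u,e(x)\cet
$$
is a smooth solution of the elliptic equation $\p_\tau^2w=Pw$ on $\R\times M$. Moreover,
$$
\p_x^\alpha w(\tau,p)=\int_I\cosh(\tau\sqrt\lambda)\,d\nu_\alpha(\lambda)=0
$$
for all $\tau$ and $\alpha$. By Aronszajn's theorem \cite{Ar}, a solution that vanishes to infinite order at a point vanishes identically. Thus $e^{-P}\Pi(I)u=0$ for all $I$, and $u=0$.
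\end{proof}

\begin{proposition}\label{prop_contact}
If the closures of $\Src^*$ and $\Rec^*$ intersect, then $\Src^*\subset\Rec^*$.
\end{proposition}
\begin{proof}
Let $x_k\in\Src^*$ and $y_k\in\Rec^*$ converge to the same point $p$.

\emph{Step 1. The maps $\Phi$ and $\Psi$ near $p$.}
By Lemma \ref{lem_compat}(a),
\begin{equation}\label{dist}
d_1(x,y)=d_2(\Phi(x),\Psi(y)),\quad x\in\Src^*,\ y\in\Rec^*.
\end{equation}
Hence $\Phi(x_k)$ and $\Psi(y_k)$ are Cauchy sequences with a common limit $p_2$. Also, $d_2(\Phi(x),p_2)=d_1(x,p)$ and $d_2(\Psi(y),p_2)=d_1(y,p)$. After passing to a subsequence, $d\Psi(y_k)$ converges to a linear isometry $L:T_pM_1\to T_{p_2}M_2$. Let $G=\exp_{p_2}\circ L\circ\exp_p^{-1}$, a diffeomorphism near $p$.

For $x\in\Src^*$ near $p$, we differentiate the square of (\ref{dist}) in $y$ at $y_k$ and get
$$
\exp_{\Psi(y_k)}^{-1}\Phi(x)=d\Psi(y_k)\exp_{y_k}^{-1}x.
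$$
In the limit, $\Phi=G$ on $\Src^*$ near $p$. In particular $d\Phi(x_k)\to L$, and the same argument shows that $\Psi=G$ on $\Rec^*$ near $p$. By (\ref{gauge}), both $\kappa_\Src$ and $\kappa_\Rec$ satisfy $d\kappa=i\kappa\beta$ on their domains near $p$, where $\beta=G^*A_2-A_1$ is smooth in a full neighborhood of $p$.

\emph{Step 2. A unitary operator.}
Define
$$
e_\Src(x)=\overline{\kappa_\Src(x)}\,e_2(\Phi(x)),\qquad
e_\Rec(y)=\overline{\kappa_\Rec(y)}\,e_2(\Psi(y)).
$$
For $t>0$ we have $e^{-tP}=(4\pi t)^{-1/2}\int_\R e^{-s^2/4t}\,\p_sW(s)\,ds$. So (\ref{compat_weak}) remains true when $W_j(t)$ is replaced by $e^{-(t+2)P_j}$, which means that
\begin{equation}\label{heat}
\bra e^{-tP_1}e_1(x),e_1(y)\cet=\bra e^{-tP_2}e_\Src(x),e_\Rec(y)\cet
\end{equation}
for $x\in\Src^*$, $y\in\Rec^*$ and $t\ge0$. In coordinates near $p$, set
$$
\theta_\alpha=(\p_1-i\beta_1)^{\alpha_1}\cdots(\p_n-i\beta_n)^{\alpha_n}(e_2\circ G).
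$$
By Step 1, $\p^\alpha e_\Src=\overline{\kappa_\Src}\theta_\alpha$ on $\Src^*$ and $\p^\alpha e_\Rec=\overline{\kappa_\Rec}\theta_\alpha$ on $\Rec^*$, near $p$. The vectors $\theta_\alpha(p)$ have the same span as the vectors $\p^\alpha e_2(p_2)$.

Pass to a subsequence so that $\kappa_\Src(x_k)\to c$ and $\kappa_\Rec(y_k)\to c'$. Differentiating (\ref{heat}) at $(x_k,y_k)$ and letting $k\to\infty$, we obtain
$$
\bra e^{-tP_1}\p^\alpha e_1(p),\p^{\alpha'}e_1(p)\cet
=\overline c\,c'\,\bra e^{-tP_2}\theta_\alpha(p),\theta_{\alpha'}(p)\cet.
$$
By Lemma \ref{lem_cyclic}, $\p^\alpha e_1(p)\ne0$ for some $\alpha$. Taking $\alpha'=\alpha$ and $t=0$ shows that $\overline cc'>0$, so $c=c'$. Using Lemma \ref{lem_cyclic} on both manifolds, we conclude that
$$
\U:e^{-tP_1}\p^\alpha e_1(p)\mapsto\overline c\,e^{-tP_2}\theta_\alpha(p)
$$
extends to a unitary operator from $L^2(M_1)$ onto $L^2(M_2)$. It intertwines the heat semigroups, and hence $\U W_1(t)=W_2(t)\U$.

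\emph{Step 3. Conclusion.}
Fix $x\in\Src^*$, differentiate (\ref{heat}) in $y$ only, and let $y=y_k\to p$. This shows that $\U e_1(x)-e_\Src(x)$ is orthogonal to all $e^{-tP_2}\theta_\alpha(p)$, so it is zero. Integration against $b\in C_0^\infty(\Src^*)$ gives $\U e^{-P_1}b=e^{-P_2}E_{\Src*}b$, that is, $\U b=E_{\Src*}b$. By (\ref{compat_weak}), $E_\Src$ is compatible with itself. It is therefore a restriction of $E_\Rec$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_global}]
Recall that $\hS\subset\Src^*$ and $\hR\subset\Rec^*$. If the closures of $\hS$ and $\hR$ intersect, then Proposition \ref{prop_contact} and Lemma \ref{lem_overlap} give the conclusion. It remains to show that these closures intersect when the sets are interlaced.

By symmetry, suppose that $y\in\overline\Rec$ lies between $x,z\in\overline\Src$. We may assume that $y\ne x$ and $y\ne z$. Let $\gamma$ be a minimizing unit speed geodesic from $x=\gamma(0)$ through $y$ to $z$. Choose $x_k\in\Src$ and $y_k\in\Rec$ converging to $x$ and $y$. Let $\gamma_k$ be a unit speed geodesic that starts at $x_k$ and minimizes up to $y_k$. As $\gamma$ is the only minimizing geodesic from $x$ to $y$, we have $\dot\gamma_k(0)\to\dot\gamma(0)$.

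Let $d_1(x,y)<t<d_1(x,z)$. The cut distance is continuous on the unit tangent bundle of a complete manifold \cite[Section III.2]{Ch}. Thus for large $k$ the geodesic $\gamma_k$ minimizes on $[0,t]$, and $\gamma_k(t)\in\Sh(\Src,\Rec)\subset\hR$. Letting $k\to\infty$ and then $t\to d_1(x,z)$, we see that $z$ is in the closure of $\hR$.
\end{proof}

\begin{proof}[Proof of the claim in Example \ref{ex_compact}]
Let $\Omega$ be the complement of a closed ball outside which $(A_1,q_1)=(A_2,q_2)$. By the Cartan--Hadamard theorem, all geodesics are minimizing and $\Omega$ is connected. Take a geodesic through distinct points $x\in\Src$ and $y\in\Rec$. Its ray beyond $y$ lies in $\Rec^*$, and the local isometry $\Psi$ is the identity near this ray. Near a point of the ray in $\Omega$, (\ref{gauge}) shows that $\kappa_\Rec$ equals a constant $c$. Now $(\mathrm{id},c)$ is an equivalence on $\Omega$, so $\Omega\subset\Rec^*$ by Lemma \ref{lem_compat}(c). In the same way $\Omega\subset\Src^*$, and Lemma \ref{lem_overlap} applies. The resulting isometry fixes $\Src$ pointwise, so it is the identity.
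\end{proof}

\section{Complementary results}\label{sec_compl}

\subsection{Measurements on a finite time interval}

\begin{theorem}\label{th_finite}
Let $M_1$ be compact. Suppose that a point of one of the sets $\Src$ and $\Rec$ lies between two points of the other. If (\ref{data}) holds for some $T>3\diam(M_1)$, then the conclusion of Theorem \ref{th_global} holds.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_start}, $E_U=(\Phi,1)$ and $(\Psi,1)$ are $T$-compatible. As this relation is symmetric, we may assume that $y\in\Rec$ lies between $x,z\in\Src$. Write $L=\diam(M_1)$ and fix $\rho$ so that $2L<2\rho<T-L$. Let $E_V$, with domain $V\supset\Rec$, be the largest equivalence that is $2\rho$-compatible with $E_U$.

We claim that $z\in V$. If not, follow a minimizing geodesic from $x$ through $y$ to $z$, and let $p$ be its first point after $y$ outside $V$. As in the proof of Proposition \ref{prop_closed}, for small $\epsilon$ there are a point $y_1$ on the geodesic between $y$ and $p$, and an equivalence $E'$ on $B(y_1,\epsilon/2)\ni p$ that equals $E_V$ near $y_1$. The identity (\ref{compat}) holds near $y$ for $|t|<T$. By Lemma \ref{lem_uc} in $V$, it holds near $(-T+L,T-L)\times\{y_1\}$. By Lemma \ref{lem_uc} in the ball, $E'$ is $(T-L-\epsilon/2)$-compatible with $E_U$. For small $\epsilon$ this gives $p\in V$, a contradiction.

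Thus $\omega=\Src\cap V$ is nonempty. Differentiating (\ref{compat}) at $t=0$, we see that $E_U$ and $E_V$ have the same restriction $E$ to $\omega$. So $E$ is $2\rho$-compatible with itself. Let $\U$ be given by Lemma \ref{lem_unitary}, and fix $\rho'\in(L,\rho)$. Since $M_1(\omega,\rho')=M_1(\omega,\rho)=M_1$, the open set of points of $M_2$ whose distance to $\Phi(\omega)$ lies in $(\rho',\rho)$ has measure zero. It is therefore empty, and as $M_2$ is connected, $\U$ maps $L^2(M_1)$ onto $L^2(M_2)$.

Write $C_j(t)=\cos(t\sqrt{P_j})$. The identity $2C_j(t)W_j(s)=W_j(s+t)+W_j(s-t)$ shows that $\U C_1(t)=C_2(t)\U$ on the dense space $\W_1(\omega,\rho')$ when $|t|<\rho-\rho'$. As $C_j(2t)=2C_j(t)^2-1$, this holds for all $t$, and integration gives $\U W_1(t)=W_2(t)\U$. Differentiating the defining property of $\U$ at $t=0$ gives $\U b=E_*b$ for $b\in C_0^\infty(\omega)$. Hence $E$ is compatible with itself.

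Theorem \ref{th_global}, with both sets equal to $\omega$, now extends $E$ to an equivalence $E_0$ of $M_1$ onto $M_2$. Both $E_0$ and $(\Psi,1)$ are $T$-compatible with $E$, so they agree on $\Rec$ by Lemma \ref{lem_compat}(b). Then both $E_0$ and $(\Phi,1)$ are $T$-compatible with $(\Psi,1)$, so they agree on $\Src$.
\end{proof}

\subsection{The sphere and Euclidean space}

\begin{proof}[Proof of Theorem \ref{th_sharp}]
\emph{Parts (i) and (iii) on the sphere.}
Every point lies between $x$ and $-x$. Hence $-\hS\subset\hR$ and $-\hR\subset\hS$, that is, $\hS=-\hR$. Moreover, $d(-y',\cdot)=\pi-d(y',\cdot)$, so $z$ lies between $y$ and $y'$ if and only if $y$ lies between $-y'$ and $z$. Therefore $\hR$ contains every minimizing arc between two of its points. Let $C\subset\R^{n+1}$ be the closure of the cone over $\hR$. We have shown that $C$ is convex.

If the closures of $\hS$ and $\hR$ are disjoint, then $C$ contains no line. So some linear functional is positive on $C\setminus\{0\}$, and its kernel gives a separating great sphere. This proves (i).

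For (iii), let $\Xi$ be the set of linear functionals that are positive on $\overline\Rec\cup(-\overline\Src)$. It is convex and, by assumption, nonempty. Suppose that $x\in\Sph^n$ lies on no separating great sphere. Then $\xi(x)\ne0$ for all $\xi\in\Xi$, and after replacing $x$ by $-x$ if necessary, $\xi(x)>0$ for all $\xi\in\Xi$. If a functional $\eta$ is nonnegative on $C$, then $\eta+\delta\xi\in\Xi$ for $\xi\in\Xi$ and $\delta>0$, whence $\eta(x)\ge0$. By the separation theorem, $x\in C$. Thus the original point lies in the closure of $\hS\cup\hR$.

\emph{Part (i) in Euclidean space.}
Let $x\in\Src$, $y\in\Rec$ and $v=y-x$. Then $x-\lambda v\in\hS$ for all $\lambda>0$. Hence
$$
w+t\lambda^{-1}(w-x+\lambda v)\in\hR,\quad w\in\hR,\ t\ge0.
$$
Letting $\lambda\to\infty$, we see that translation by $tv$ maps the closure of $\hR$ into itself. By continuity, this is true for all $v\in\overline\Rec-\overline\Src$. If there is no separating hyperplane, then the convex hull of the compact set $\overline\Rec-\overline\Src$ contains the origin. So $\sum_{k=1}^N\lambda_k(y_k-x_k)=0$ for some $\lambda_k>0$, $x_k\in\overline\Src$ and $y_k\in\overline\Rec$. It follows that
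$$
x_1=y_1+\sum_{k=2}^N\frac{\lambda_k}{\lambda_1}(y_k-x_k)
$$
belongs to the closure of $\hR$.

\emph{Part (ii).}
Let $r$ be the signed distance from $H$. Away from the poles of the sphere, the manifold is $(-L,L)\times H$ with the metric $dr^2+w(r)^2g_H$. Here $L=\pi/2$ and $w=\cos r$ on the sphere, while $L=\infty$ and $w=1$ in Euclidean space. Choose the sign of $r$ and a small $a>0$ so that $r<-a$ on $\overline\Src$ and $r>a$ on $\overline\Rec$. Take $Q\in C_0^\infty((-a,a))$ with $Q\ge0$ and $Q'(0)\ne0$, and set
$$
q_1=Q(r),\qquad q_2=Q(-r).
$$
Then $dq_1\ne dq_2$ on $H$. We have $(P_j+\tau^2)^{-1}=\int_0^\infty e^{-\tau t}W_j(t)\,dt$ for $\tau>0$. By uniqueness of the Laplace transform and density, it suffices to show that
$$
(P_1+\tau^2)^{-1}b=(P_2+\tau^2)^{-1}b\quad\text{on $\{r>a\}$}
$$
for all $b\in C_0^\infty((-L,-a)\times H)$ and $\tau>0$.

We expand in spherical harmonics on $H$, or take the Fourier transform along $H$. Each mode of $(P_j+\tau^2)^{-1}b$ is a bounded solution of
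\begin{equation}\label{ode}
-w^{1-n}(w^{n-1}U_j')'+(\mu w^{-2}+q_j+\tau^2)U_j=b_\mu,
\end{equation}
where $\mu\ge0$ and $b_\mu\in C_0^\infty((-L,-a))$. The solutions of the homogeneous equation on $(a,L)$ that are bounded near $L$ are the multiples of a single function $\phi$, which is independent of $j$. Let $\phi_j^\pm$ be the solution of the homogeneous equation on $(-L,L)$ that equals $\phi(\pm r)$ for $\pm r>a$. The Wronskian
$$
c_j=w^{n-1}\big((\phi_j^-)'\phi_j^+-\phi_j^-(\phi_j^+)'\big)
$$
is constant, and it is nonzero because $q_j+\tau^2>0$. Variation of constants in (\ref{ode}) gives
$$
U_j(r)=\frac{\phi(r)}{c_j}\int_{-L}^{-a}\phi(-s)\,b_\mu(s)\,w(s)^{n-1}\,ds,\quad r>a.
$$
Since $w$ is even and $q_2(r)=q_1(-r)$, we have $\phi_2^\pm(r)=\phi_1^\mp(-r)$. Evaluating the Wronskians at $r=0$ gives $c_1=c_2$. Hence $U_1=U_2$ for $r>a$.
\end{proof}

\end{document}
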